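# Operator Scaling with Arbitrary Marginals via Newton Lifting, and the Complexity of Brascamp–Lieb Constants

Claude

*Autonomous unpublished manuscript*

**Abstract**

We give a deterministic algorithm for operator scaling with *arbitrary marginals*, and more generally for scaling representations of acyclic quivers. Its number of arithmetic operations is polynomial in the dimensions and in $\log(1/\varepsilon)$. The count is independent of the marginals, and the largest entry $M$ of the input contributes only a factor $\log\log M$. Earlier bounds were polynomial in $1/\varepsilon$ or in the common denominator of the marginals. For doubly stochastic scaling we remove the dependence on the entries altogether.

We also show why arithmetic operations, rather than bit operations, have to be counted. Scalings may need exponentially many bits. Approximating Brascamp–Lieb constants to high precision is polynomial-time *equivalent* to PosSLP, and deciding whether they are finite is at least as hard as polynomial identity testing.

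# 1 Introduction

Operator scaling asks for changes of bases that balance a tuple of matrices. Allen-Zhu, Garg, Li, Oliveira and Wigderson [AGLOW18] solved the doubly stochastic version in time polynomial in the input size and in $\log(1/\varepsilon)$. Many applications, notably Brascamp–Lieb inequalities, need other marginals, and for these no comparable bound has been known.

In this paper we prove such a bound for all marginals in the arithmetic model. We also determine the Turing complexity of computing Brascamp–Lieb constants.

An *operation* means an addition, subtraction, multiplication, division or comparison of real numbers, at unit cost. We use no roots, floor function or randomness.

Section 1.1 states the main theorem and Section 1.2 its sharpening for doubly stochastic scaling. Section 1.3 states the lower bounds, and Section 2 explains the methods.

## 1.1 Operator scaling with arbitrary marginals

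We are given $d\times d$ matrices $A_1,\dots,A_m$, with Gaussian integer entries of modulus at most $M\ge4$, and vectors $p,q\in[0,1]^d$. We seek invertible $L,R$ such that the matrices $B_a=LA_aR$ satisfy, up to error $\varepsilon$,
$$\textstyle\sum_a B_a^\dagger B_a=\operatorname{diag}(p),\qquad \sum_a B_aB_a^\dagger=\operatorname{diag}(q). \tag{1.1}$$
The doubly stochastic case is $p=q=(1,\dots,1)$. The general problem reduces to scaling a representation of an acyclic quiver with a real weight [Kin94]. So do block operator scaling and Brascamp–Lieb scaling.

Franks [Fra18] solved (1.1) in time polynomial in $1/\varepsilon$. The algorithms of [GGOW18] for Brascamp–Lieb data and of [IOS24] for quiver semistability are polynomial in the common denominator of the weights, and so exponential in their bit length. The recent methods of [Hir26, DSW26] are polynomial in $1/\varepsilon$.

Second-order and interior-point methods [AGLOW18, BFGOWW19, HNW23] depend logarithmically on $\varepsilon$, but polynomially on the geodesic distance to a solution. See [CNW26] for an obstruction to better barriers. We will see that this distance can be exponential. To our knowledge, a $\mathsf{poly}(\log(1/\varepsilon))$ bound for general marginals was known only in special cases, such as matrix scaling [LSW00] and frame scaling [DR24].

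**Theorem M1** (informal)**.** *Operator scaling with arbitrary real marginals can be solved deterministically with $\mathsf{poly}(d,m,\log(1/\varepsilon))\cdot\log\log M$ operations. The same holds for all acyclic quivers with arbitrary real weights.*

For rational weights written in binary, polynomially many operations therefore decide scalability exactly and compute the log-capacity to additive error $\varepsilon$.

## 1.2 Doubly stochastic scaling

In the setting of [AGLOW18], Theorem M1 lowers the dependence of the operation count on $M$ from $\mathsf{poly}(\log M)$ to $\log\log M$. A preprocessing step removes it.

**Theorem M2** (informal)**.** *Doubly stochastic operator scaling can be solved deterministically with $\mathsf{poly}(d,m,\log(1/\varepsilon))$ operations, for arbitrary complex input matrices.*

This extends the real-model bounds of [LSW00, DR24] to operators. It is not a bit-complexity bound, because the intermediate numbers can be doubly exponential. In the Turing model, [AGLOW18] remains the reference for this case.

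## 1.3 Brascamp–Lieb constants and polynomial identity testing

A Brascamp–Lieb datum consists of surjections $L_j:\mathbb R^d\to\mathbb R^{d_j}$ and exponents $p_j>0$. Its constant $\mathrm{BL}$ is the least $C\le\infty$ such that
$$\int\prod_j f_j(L_jx)^{p_j}\,dx\le C\prod_j\Big(\int f_j\Big)^{p_j}\qquad\text{for all } f_j\ge0 .$$
By [BCCT08], it is finite if and only if $\sum_jp_jd_j=d$ and $\dim U\le\sum_jp_j\dim L_jU$ for every subspace $U$. Deciding this is in $\mathsf P$ for maps of rank two [HIOS23]. In general, as Hirai [Hir26] notes, it is known neither to be in $\mathsf P$ nor to be $\mathsf{NP}$-hard.

PosSLP is the problem of deciding whether an integer given by a straight-line program is positive. It lies in the counting hierarchy. Deciding whether that integer is zero is equivalent to polynomial identity testing (PIT) for arithmetic circuits [ABKM09].

**Theorem M3** (informal)**.** *Computing $\log\mathrm{BL}$ to a given number of bits is polynomial-time equivalent to PosSLP. Deciding finiteness is in $\mathsf P^{\mathrm{PosSLP}}$, and is PIT-hard already for maps of rank at most three. Approximate scalings may require exponentially many bits.*

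So a Turing-model version of Theorem M1 for quivers is false if the scaling must be written in binary. If only the capacity is required, such a version is equivalent to $\mathrm{PosSLP}\in\mathsf P$. Even a deterministic polynomial-time finiteness test would imply new circuit lower bounds [KI04].

## 1.4 Open problems

1. Can the factor $\log\log M$ be removed for all marginals?
2. Is finiteness of the Brascamp–Lieb constant in $\mathsf{BPP}$? We place it only between PIT and PosSLP.
3. Does Theorem M1 extend to tensor scaling? Large distances occur there too [FR21], but our long step uses the structure of quivers.

# 2 Techniques and proof overview

## 2.1 The algorithm

The error of a scaling is a Hermitian matrix $r$. Linial, Samorodnitsky and Wigderson [LSW00] find a large gap in the error and rescale one side of the gap. In a noncommutative problem this creates an off-diagonal error that can cancel the gain. The same term limits the Forster transform algorithm of [DTK23], as discussed in [DR24]. We control it in three steps.

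- **Short step.** A proximal step of polynomial length either reduces $\|r\|$ by a constant factor, or produces a subspace $U$ above a spectral gap of $r$ such that the block of the matrices *entering* $U$ is exponentially small.
- **Newton lifting.** Let $E$ be the block *leaving* $U$. We tilt $U$ to make $E$ as small as possible. The gap makes this least-squares problem well conditioned. Each Newton step either squares $\|E\|$, or leaves $E$ almost orthogonal to all the changes that tilting can cause.
- **Long step.** In the second case, magnifying $E$ creates almost no off-diagonal error, however small $E$ is. One rescaling then reduces $\|r\|$ by a factor $1-\Omega(n^{-4})$, where $n$ is the total dimension.

If $\|E\|$ keeps squaring, then after polynomially many steps it is small enough to prove that no scaling exists.

The cost of travelling a distance $R$ in a long step is only $O(\log R)$ Newton steps. The scheme resembles Langton's semistable reduction [Lan75], accelerated by Hensel lifting. The proximal step is computed by a variant of the box-constrained Newton method of [AGLOW18].

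## 2.2 The lower bounds

We encode a number $x$ by the line through $(1,x)$, as in von Staudt's constructions. Giving gate $k$ of a circuit the exponent $3^{-k}$ lets each gate outweigh all later uses of its value. The constant of the resulting datum is exactly $|x_s|^{-3^{-s}}$, where $x_s$ is the output of the circuit.

# 3 Preliminaries

We write $\|\cdot\|$ for the Frobenius norm of a matrix or of a tuple, and put $\kappa(g)=\|g\|\,\|g^{-1}\|$. We work over $\mathbb C$. For real input, Sections 3–6 hold verbatim over $\mathbb R$.

## 3.1 Quiver scaling

Let $V=V_1\oplus\dots\oplus V_k$ have nonzero summands and total dimension $n\ge2$. A subspace or map is *graded* if it respects this decomposition. Fix $m$ arrows $a$, each with a tail $t(a)$ and a head $h(a)>t(a)$.

A *representation* is a tuple $A=(A_a)$ of $n\times n$ matrices such that $A_a$ maps $V_{t(a)}$ into $V_{h(a)}$ and vanishes on the other summands. The group $G$ of invertible graded matrices acts by $g\cdot A=(gA_ag^{-1})$.

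For a weight $\theta\in[-1,1]^k$, put $\theta(U)=\sum_v\theta_v\dim U_v$. We always assume $\theta(V)=0$. With $\Theta=\bigoplus_v\theta_vI_{V_v}$, the *moment map* and the *residual* are
$$\mu(A)=\textstyle\sum_a(A_a^\dagger A_a-A_aA_a^\dagger),\qquad r(A)=\Theta-\mu(A).$$
Both are graded, Hermitian and traceless.

An *$\varepsilon$-scaling* is an element $g\in G$ with $\|r(g\cdot A)\|\le\varepsilon$. A *subrepresentation* is a graded subspace $U$ invariant under every $A_a$. It is *violating* if $\theta(U)>0$. Doubly stochastic scaling is the case $V=\mathbb C^d\oplus\mathbb C^d$ with $\theta=(1,-1)$.

**Lemma 3.1.**

*(a) If $U$ is a subrepresentation of $A$, then $\|r(g\cdot A)\|\ge\theta(U)/\sqrt n$ for all $g\in G$.*

*(b) If $\|r(A)\|\le3n$, then $\|A\|\le2n^2$.*

*(c) If moreover $\|A'-A\|\le\xi\le1$, then $\|r(A')-r(A)\|\le10n^2\xi$.*

## 3.2 The potential

On graded positive definite matrices $X=g^\dagger g$, define
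$$f(X)=\|g\cdot A\|^2+\textstyle\sum_v\theta_v\ln\det X_v .$$
Let $B=g\cdot A$, and let $H$ be graded and Hermitian with eigenvalues $h_i$. In a graded orthonormal eigenbasis of $H$, put $y_{ij}=\sum_a|(B_a)_{ij}|^2$. Then
$$f(g^\dagger e^{tH}g)=\textstyle\sum_{i,j}y_{ij}e^{t(h_i-h_j)}+t\operatorname{Tr}(\Theta H)+\text{const}. \tag{3.1}$$
So $f$ is geodesically convex, and its gradient in the frame $g$ is $r(B)$. In the doubly stochastic case, $\inf f$ is $d$ plus the logarithm of Gurvits' capacity.

The next lemma is a form of the usual relation between capacity and scaling error (compare [BFGOWW19]).

**Lemma 3.2.** *Suppose $N\theta$ is integral and $\zeta=\|r(g\cdot A)\|\le1/(2N\sqrt n)$. Then $A$ has no violating subrepresentation, and $f(g^\dagger g)-\inf f\le4n^{5/2}N\zeta$.*

## 3.3 Bounds from quantifier elimination

**Fact 3.3** ([BPR06, Theorem 14.16])**.** *Let $S\subseteq\mathbb R^\ell$ be defined by an existential formula in $k$ variables in all. Suppose its polynomials have degree $\mathsf{poly}(k)$ and integer coefficients of modulus at most $M\ge2$. Then $S$ has a quantifier-free description by polynomials of degree at most $2^{\mathsf{poly}(k)}$, with integer coefficients of modulus at most $M^{2^{\mathsf{poly}(k)}}$.*

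**Lemma 3.4.** *Let $S$ be as in Fact 3.3.*

*(a) If $\ell=1$ and $\inf S>0$, then $\inf S\ge M^{-2^{\mathsf{poly}(k)}}$.*

*(b) From $M$, with $\mathsf{poly}(k)$ operations, one can compute an integer point with coordinates at most $M^{2^{\mathsf{poly}(k)}}$ that lies outside $S$ whenever $S$ has empty interior.*

Part (b) is the standard use of fast-growing integers as generic points [HS80, Koi97]. The proofs for this section are in Appendix A.

# 4 The short step

Throughout Sections 4 and 5, fix $0<\Delta\le2n$ and put
$$\gamma=\frac{\Delta}{4n^2}\le\frac14,\qquad K=\frac{100n^2}{\gamma}.$$
Given a decomposition $V=U\oplus W$ into nonzero coordinate subspaces, write a representation $B$ in blocks as
$$B_a=\begin{pmatrix}P_a&F_a\\E_a&Q_a\end{pmatrix}.$$
Thus $E$ leaves $U$ and $F$ enters $U$. For graded maps $\varphi:U\to W$, put $D\varphi=(Q_a\varphi-\varphi P_a)_a$. The adjoint of $D$ is $D^*Y=\sum_a(Q_a^\dagger Y_a-Y_aP_a^\dagger)$.

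With sums over $a$ understood, the blocks of $r=r(B)$ are
$$\begin{aligned}r_{UU}&=\Theta_U-\mu(P)-E^\dagger E+FF^\dagger,\\ r_{WW}&=\Theta_W-\mu(Q)+EE^\dagger-F^\dagger F,\\ r_{WU}&=-D^*E-(F^\dagger P-QF^\dagger).\end{aligned}\tag{4.1}$$

**Definition 4.1.** *For $\tau\le K^{-4}$, we call $B$ $\tau$-split with respect to $U\oplus W$ if*
$$\|r\|\le\Delta+\tau,\qquad\lambda_{\min}(r_{UU})-\lambda_{\max}(r_{WW})\ge3\gamma-2\tau,\qquad\|r_{WU}\|\le\tau,\qquad\|F\|\le\tau .$$

By Lemma 3.1, a $\tau$-split $B$ has $\|B\|\le2n^2$. Also, every representation within distance $\xi$ of it is $(\tau+K\xi)$-split, provided $\tau+K\xi\le K^{-4}$.

**Lemma 4.2** (short step)**.** *Suppose $\|r(B)\|\le\Delta$. With $\mathsf{poly}(n,m,\log K)$ operations we can find $h\in G$, of condition number $e^{O(n^2\log K)}$, and establish one of the following.*

1. *$\|r(h\cdot B)\|\le3\Delta/4$.*
2. *$h\cdot B$ is $K^{-7}$-split with respect to a decomposition that we also find.*

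The proof is in Appendix B.

# 5 Newton lifting and the long step

**Lemma 5.1.** *If $B$ is $K^{-4}$-split, then $\theta(U)\ge\gamma/2$, and $\|D\varphi\|^2\ge\gamma\|\varphi\|^2$ for every graded $\varphi:U\to W$.*

The second claim is a quantitative form of the familiar fact that there are no homomorphisms from higher slope to lower slope.

**Definition 5.2.** *A split $B$ is* transversal *if $E\ne0$ and $\|D^*E\|\le\gamma\|E\|/10$.*

The condition puts no lower bound on the size of $E$.

**Lemma 5.3** (long step)**.** *Let $B$ be $K^{-4}$-split and transversal. With $\mathsf{poly}(n,m,\log K)$ operations we can find $s\in[1,\,1+1/\|E\|]$ such that $h=I_U\oplus sI_W$ satisfies*
$$\|r(h\cdot B)\|\le\Big(1-\frac1{64n^4}\Big)\Delta .$$

When $B$ is not transversal, we apply the *Newton step*
$$B\leftarrow\begin{pmatrix}I&0\\\varphi&I\end{pmatrix}\cdot B,\qquad\varphi=(D^*D)^{-1}D^*E .$$
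It is computed exactly with $\mathsf{poly}(n,m)$ operations.

**Lemma 5.4** (lifting)**.** *Start from a $K^{-7}$-split representation, and apply Newton steps as long as the current one is not transversal. Then:*

*(a) all iterates are $K^{-4}$-split;*

*(b) if the $j$-th iterate is not transversal, it has $\|E\|\le2^{-2^j}$;*

*(c) the product of the steps has condition number at most $2$.*

The proofs are in Appendix C.

# 6 Operator scaling: final theorem

Let $J=\bigoplus_vvI_{V_v}$. In Algorithm 1, $B$ always denotes $g\cdot A$, and each step multiplies $g$ on the left.

**Algorithm 1** Quiver scaling

**Input:** a representation $A$, a weight $\theta$, and $\varepsilon,\delta\in(0,1/2)$.

1. Set $g\leftarrow(2+2\|A\|^2)^{-J}$ and $\Delta\leftarrow2n$.
2. While $\Delta>\varepsilon$, perform the following *phase*.
   - (a) Apply the short step. In its first outcome, go to (d).
   - (b) If $\kappa(g)^2\|E\|^2\le\delta^2$, **return** $\widetilde A=g^{-1}\cdot B^\circ$ and $g^{-1}U$, where $B^\circ$ is $B$ with $E$ set to zero. Otherwise, if $B$ is not transversal, apply a Newton step and repeat (b).
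   - (c) Apply the long step.
   - (d) Set $\Delta\leftarrow(1-1/(64n^4))\Delta$.
3. **Return** $g$.

**Theorem 6.1.** *For arbitrary complex $A$, Algorithm 1 performs at most*
$$\mathsf{poly}(n,m,\log(1/\varepsilon))\cdot\log\log\big((4+\|A\|)/\delta\big)$$
*operations. It returns either an $\varepsilon$-scaling, or a representation $\widetilde A$ with $\|\widetilde A-A\|\le\delta$ together with a subrepresentation $\widetilde U$ of $\widetilde A$ satisfying $\theta(\widetilde U)\ge\varepsilon/(8n^2)$.*

*Proof.* Step 1 multiplies every entry by at most $1/(2+2\|A\|^2)$. So $\|B\|\le1/4$ and $\|r(B)\|\le2n$. By Lemmas 4.2, 5.3 and 5.4, the bound $\|r(B)\|\le\Delta$ holds at the start of each phase. Hence there are at most $T=O(n^4\log(n/\varepsilon))$ phases, and Step 3 returns an $\varepsilon$-scaling.

If Step (b) returns, then $\|\widetilde A-A\|\le\kappa(g)\|E\|\le\delta$. The subspace $g^{-1}U$ is a subrepresentation of $\widetilde A$. By Lemma 5.1 its weight is at least $\gamma/2\ge\varepsilon/(8n^2)$.

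It remains to count the Newton steps. Put $u=\kappa(g)/\delta$. By Lemma 5.4, a phase makes $O(1+\log\log u)$ Newton steps, where $u$ is taken after the short step. A long step is made only when $\|E\|>1/u$, so it has $s\le1+u$.

One phase therefore replaces $u$ by at most $e^{O(n^2\log K)}u^2$, and $\log K=O(\log(n/\varepsilon))$. Initially $u\le n(2+2\|A\|^2)^n/\delta$. So throughout the run,
$$\log\log u\le O(T)+\log\log\big((4+\|A\|)/\delta\big).\qquad\square$$

For fixed dimensions $\dim U_v$, the representations having such a subrepresentation form a closed set, because Grassmannians are compact. Taking $\delta$ small in Theorem 6.1 thus recovers King's criterion [Kin94]: $\varepsilon$-scalings exist for all $\varepsilon$ if and only if no subrepresentation is violating. We then call $A$ *scalable*.

**Theorem M1.** *Let $A$ have Gaussian integer entries of modulus at most $M\ge4$, and let $\theta$ be any real weight. With $\mathsf{poly}(n,m,\log(1/\varepsilon))\cdot\log\log M$ operations, a deterministic algorithm finds either an $\varepsilon$-scaling, or the dimension vector of a subrepresentation $U$ of $A$ with $\theta(U)\ge\varepsilon/(8n^2)$.*

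*Proof.* For a dimension vector $\beta$, let $S_\beta$ be the set of $t$ for which there exist a representation $\widetilde A$ and a graded orthogonal projection $\Pi$ of ranks $\beta$ with
$$(I-\Pi)\widetilde A_a\Pi=0\ \text{ for all }a,\qquad\|\widetilde A-A\|^2\le t .$$
Suppose $A$ has no subrepresentation of dimension vector $\beta$. Then $\inf S_\beta>0$ by closedness, so Lemma 3.4(a) gives $\inf S_\beta\ge M^{-2^{\mathsf{poly}(n,m)}}$.

Compute by repeated squaring a number $\delta=M^{-2^{\mathsf{poly}(n,m)}}$ whose square is below this bound, and apply Theorem 6.1. In its second outcome, $A$ itself has a subrepresentation with the dimension vector of $\widetilde U$. $\square$

**Corollary 6.2** (capacity and Brascamp–Lieb constants)**.** *Suppose in addition that $N\theta$ is integral. With $\mathsf{poly}(n,m,\log N,\log(1/\varepsilon),\log\log M)$ operations we can decide whether $A$ is scalable and, if it is, compute $\inf f$ to additive error $\varepsilon$.*

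*In particular, for a rational Brascamp–Lieb datum, polynomially many operations decide whether $\mathrm{BL}<\infty$ and compute $\ln\mathrm{BL}$ to additive error $\varepsilon$.*

**Corollary 6.3** (prescribed marginals)**.** *Let $A_1,\dots,A_m$ be $d\times d$ Gaussian integer matrices with entries of modulus at most $M$. Let $p,q\in[0,1]^d$ be nonincreasing with equal sums. With $\mathsf{poly}(d,m,\log(1/\varepsilon))\cdot\log\log M$ operations, we can either solve (1.1) to Frobenius error $\varepsilon$, or correctly report that it cannot be solved to arbitrarily small error.*

The corollaries are proved in Appendix D.

# 7 Removing the dependence on the entries

In this section $V=\mathbb C^d\oplus\mathbb C^d$ and $\theta=(1,-1)$. Theorem 6.1 tolerates doubly exponential conditioning, so a very crude preconditioner is enough.

**Lemma 7.1.** *There is an explicit $\Gamma=2^{2^{\mathsf{poly}(d,m)}}$ with the following property. Given any complex $A$, with $\mathsf{poly}(d,m)$ operations we can decide whether $A$ is scalable. If it is, we also find $g$ such that $\|g\cdot A\|\le\Gamma$ and every representation within distance $1/\Gamma$ of $g\cdot A$ is scalable.*

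The proof is in Appendix E.

**Theorem M2.** *Given arbitrary complex $d\times d$ matrices $A_1,\dots,A_m$, a deterministic algorithm with $\mathsf{poly}(d,m,\log(1/\varepsilon))$ operations decides whether they are scalable. If they are, it finds a doubly stochastic $\varepsilon$-scaling $g$ that also satisfies $f(g^\dagger g)\le\inf f+\varepsilon$.*

*Proof.* Apply Lemma 7.1, and then Theorem 6.1 with $\delta=1/\Gamma$ and accuracy $\varepsilon/(4n^{5/2})$. The second outcome cannot occur. Lemma 3.2 with $N=1$ gives the bound on $f$. $\square$

# 8 Lower bounds for Brascamp–Lieb constants

A straight-line program sets $x_0=1$. For $k=1,\dots,s$ it sets $x_k=x_i\pm x_j$ or $x_k=x_ix_j$, where $i,j<k$.

We build a datum on $\mathbb R^{3s+1}$, with coordinates $a_0$ and $a_k,b_k,c_k$ for $1\le k\le s$. Define linear forms as follows.

- Put $o_0=a_0$.
- For a gate $x_k=x_i\pm x_j$, put $o_k=b_k\pm c_k$ and $t_k=a_k$.
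- For a gate $x_k=x_ix_j$, put $o_k=c_k$ and $t_k=b_k$.

The maps and exponents are listed below, where $i,j$ are the operands of gate $k$. The last column is explained and used in Appendix F.

| map | exponent | pivots |
|---|---|---|
| $(a_k,b_k,c_k)$ for $k\ge1$ | $1-3^{-k}$ | $\ell_k,\ \hat c_k,\ \hat b_k$ |
| $(a_i+a_k,\ o_i+b_k)$ for $k\ge1$ | $3^{-k}$ | $\ell_i,\ \hat b_k$ |
| $(a_j+t_k,\ o_j+c_k)$ for $k\ge1$ | $3^{-k}$ | $\ell_j,\ \hat c_k$ |
| $a_k$ for $0\le k<s$ | $w_k$ | $\ell_k$ |
| $o_s$ | $3^{-s}$ | $\ell_s$, if $x_s\ne0$ |

Here $w_k$ is $3^{-k}$ minus the total exponent of the rank-two maps that use $x_k$ as an operand. That total is at most $2\sum_{k<l\le s}3^{-l}<3^{-k}$, so $w_k>0$.

**Proposition 8.1.** *This datum has $\mathrm{BL}=|x_s|^{-3^{-s}}$. In particular, $\mathrm{BL}=\infty$ exactly when $x_s=0$.*

**Theorem M3.** *Consider rational Brascamp–Lieb data, with all numbers and $\varepsilon$ written in binary.*

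*(a) Computing $\ln\mathrm{BL}$ to additive error $\varepsilon$, under the promise $\mathrm{BL}<\infty$, is equivalent to PosSLP under polynomial-time Turing reductions.*

*(b) Deciding whether $\mathrm{BL}=\infty$ is in $\mathsf P^{\mathrm{PosSLP}}$, and PIT reduces to it in polynomial time.*

*(c) There are data of total dimension $n=O(s)$, with $\mathrm{BL}=1$ and exponents of $O(s)$ bits, for which every $\varepsilon$-scaling with $\varepsilon=3^{-s}/(2\sqrt n)$ has $\kappa(g)\ge2^{2^{\Omega(s)}}$.*

*All three lower bounds hold for maps of rank at most $3$ with entries in $\{0,\pm1\}$.*

# Appendix

## A Missing Proofs for Section 3

*Proof of Lemma 3.1.* (a) Let $\Pi$ be the orthogonal projection onto $gU$. The block of $g\cdot A$ leaving $gU$ is zero. So the first line of (4.1), in an adapted orthonormal basis, gives $\operatorname{Tr}(\Pi r)=\theta(U)+\|F\|^2$. Now use $\|\Pi\|\le\sqrt n$.

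(b) Let $J=\bigoplus_vvI_{V_v}$. Then
$$\|A\|^2\le\textstyle\sum_a(h(a)-t(a))\|A_a\|^2=-\operatorname{Tr}(J\mu(A))\le n^{3/2}(\sqrt n+3n)\le4n^4 .$$

(c) We have $\|\mu(A')-\mu(A)\|\le2(\|A\|+\|A'\|)\xi\le10n^2\xi$. $\square$

*Proof of Lemma 3.2.* A violating subrepresentation would have weight at least $1/N$, contradicting Lemma 3.1(a).

For the second claim we may assume $g=I$. Put $\alpha=N\sqrt n\,\zeta\le1/2$. Fix $H$, and regard $y_{ij}$ in (3.1) as an acyclic flow from basis vector $j$ to basis vector $i$. Its net outflow at $j$ is $\Theta_{jj}-r_{jj}$.

A set $S$ of basis vectors with $\theta(S)>0$ has $\theta(S)\ge1/N$. So the flow leaving $S$ is at least $\theta(S)-\sqrt n\zeta\ge(1-\alpha)\theta(S)$. By the max-flow min-cut theorem, there is a flow $z$ with net outflows $\Theta_{jj}$ and $0\le z\le y/(1-\alpha)$.

Write $|y|=\sum y_{ij}$. An acyclic flow with net outflow vector $b$ has total at most $n\|b\|_1$. Applying this to $z$ and to $y-(1-\alpha)z$ gives $|z|\le n^2$ and $|y|\le|z|+2n^2\alpha$. Since $(1-\alpha)e^w-w\ge1+\ln(1-\alpha)\ge1-2\alpha$,
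$$f(e^H)=\textstyle\sum_{i,j}\big(y_{ij}e^{h_i-h_j}-z_{ij}(h_i-h_j)\big)\ge(1-2\alpha)|z|\ge|y|-4n^2\alpha .$$
Finally, $f(I)=|y|$. $\square$

*Proof of Lemma 3.4.* Every boundary point of $S$ is a zero of some nonzero polynomial in the quantifier-free description. Part (a) follows from Cauchy's bound on roots.

In (b), every point of $S$ is a boundary point. Let $e$ be a power of two exceeding the degree bound, and let $w$ exceed the coefficient bound by at least $2$. The substitution $(w,w^e,\dots,w^{e^{\ell-1}})$ keeps distinct monomials distinct. So by Cauchy's bound, none of these polynomials vanishes there. The point is computed by repeated squaring. $\square$

## B Missing Proofs for Section 4

*Proof of Lemma 4.2.* Let $f$ be the potential of $B$, and let $\mathrm{dist}$ be the affine-invariant distance, so that $\mathrm{dist}(I,X)=\|\ln X\|$. Put
$$\lambda=\frac{\gamma}{6\lceil\log_2K\rceil},\qquad\rho=\frac\Delta\lambda=O(n^2\log K),\qquad\Phi(X)=f(X)+\frac\lambda2\,\mathrm{dist}(I,X)^2 .$$
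The function $\Phi$ is $\lambda$-strongly geodesically convex. Let $e^{H_*}$ be its minimizer.

**The exact proximal point.** Put $B_*=e^{H_*/2}\cdot B$ and $R=r(B_*)$. Optimality says that $R=-\lambda H_*$. Convexity of $t\mapsto f(e^{tH_*})$ gives
$$\langle r(B),H_*\rangle\le\langle R,H_*\rangle=-\|R\|\,\|H_*\| .$$
Hence $\|R\|\le\Delta$ and $\|H_*\|\le\rho$.

Suppose $\|R\|\ge\Delta/2$. Since $R$ is traceless, its spectrum has width at least $2\|R\|/\sqrt n$. So two consecutive eigenvalues differ by at least $\Delta/n^{3/2}\ge4\gamma$.

Take any spectral gap of size at least $3\gamma$. Let $U$ and $W$ be the spectral subspaces above and below it. They are graded, and $R_{WU}=0$. Because $B_*=e^{-R/(2\lambda)}\cdot B$, the block of $B_*$ entering $U$ has norm at most
$$\|B\|\,e^{-3\gamma/(2\lambda)}\le2n^2K^{-9}\le K^{-8}.$$
So $Y\cdot B_*$ is $K^{-8}$-split, for any graded unitary $Y$ taking $U$ to a coordinate subspace.

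**Computing the proximal point.** Convexity gives $f(X)\ge f(I)-\Delta\,\mathrm{dist}(I,X)$. So on the set $\{\Phi\le\Phi(I)+\lambda\}$ we have
$$\mathrm{dist}(I,X)\le3\rho,\qquad\omega:=\Phi(X)-\min\Phi\le2\lambda\rho^2 .$$
At a point $X=g^\dagger g$ of this set, the gradient of $\Phi$ is $\nabla=r(g\cdot B)+\lambda\ln(gg^\dagger)$. On graded Hermitian matrices, define the quadratic form
$$\mathcal Q(H)=\textstyle\sum_a\|[H,(g\cdot B)_a]\|^2+\lambda\|H\|^2 .$$

The sectional curvature lies in $[-1,0]$. By Hessian comparison, the Hessian of $\frac12\mathrm{dist}(I,\cdot)^2$ lies between $1$ and $1+\mathrm{dist}(I,\cdot)$. Together with (3.1), this gives, for $\|H\|\le1/2$,
$$\frac{\mathcal Q(H)}{2e}\le\Phi(g^\dagger e^Hg)-\Phi(X)-\langle\nabla,H\rangle\le3\rho\,\mathcal Q(H).\tag{B.1}$$

Let $H_0$ minimize $\langle\nabla,H\rangle+\mathcal Q(H)/2$, and put $\nu=\mathcal Q(H_0)=-\langle\nabla,H_0\rangle$. The minimizer of $\Phi$ is within distance $4\rho$ of $X$. Moving a fraction $1/(8\rho)$ of the way to it gains at least $\omega/(8\rho)$ by convexity, and at most $e\nu/2$ by (B.1). Thus $\nu\ge\omega/(11\rho)$.

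Take the step $tH_0$ with $t=\min\{1/(6\rho),\,1/(2\|H_0\|)\}$. By (B.1), it gains at least $t\nu/2$.

- If $t=1/(6\rho)$, the gain is at least $\omega/(132\rho^2)$.
- Otherwise $\|H_0\|>3\rho$, and the gain is at least $\lambda\|H_0\|/4\ge3\omega/(8\rho)$.

Starting at $I$, after $O(\rho^2\log(\rho/\xi))$ steps we have $\omega\le\lambda\xi^2/2$. Then $\mathrm{dist}(X,e^{H_*})\le\xi$, and hence $\|\ln X-H_*\|\le\xi$.

**Precision.** Throughout, $g$ and $g^{-1}$ have norm $e^{O(\rho)}$, we have $\mathcal Q(H)\ge\lambda\|H\|^2$, and $\Phi$ is $e^{O(\rho)}$-Lipschitz. The entries of $B$ and $\theta$ are bounded, so they can be rounded by comparisons. Standard numerical routines with $\mathsf{poly}(n,m,\rho,\log(1/\xi))$ bits then perform each step with an error in $\Phi$ below $\lambda\xi^2/(1000\rho^2)$. This preserves the conclusion.

Take $\xi=e^{-C\rho}$ for a large constant $C$. From our approximation of $R=-\lambda H_*$, we can verify that $\|R\|\le2\Delta/3$ or that $\|R\|\ge\Delta/2$.

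In the first case, let $h$ approximate $e^{H_*/2}$. This gives outcome 1.

In the second case, locate a gap of size at least $3\gamma$. Its spectral projection is known to within $\xi\cdot\mathsf{poly}(K)$, so pivoted Gram–Schmidt in each $V_v$ approximates a suitable $Y$. Let $h$ approximate $Ye^{H_*/2}$ so well that $\|h\cdot B-Y\cdot B_*\|\le K^{-9}$. Then $h\cdot B$ is $2K^{-8}$-split, which gives outcome 2.

In both cases $h$ is a rational graded matrix, and it is applied *exactly* to the unrounded $B$. $\square$

## C Missing Proofs for Section 5

*Proof of Lemma 5.1.* Put $\tau=K^{-4}$. The matrix $r$ is traceless, and the gap between $r_{UU}$ and $r_{WW}$ is at least $2\gamma$. Comparing average eigenvalues gives
$$\operatorname{Tr}r_{UU}\cdot\Big(\frac1{\dim U}+\frac1{\dim W}\Big)\ge2\gamma ,$$
so $\operatorname{Tr}r_{UU}\ge\gamma$. By (4.1), $\theta(U)=\operatorname{Tr}r_{UU}+\|E\|^2-\|F\|^2\ge\gamma/2$.

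Next put $R_U=\Theta_U-\mu(P)$ and $R_W=\Theta_W-\mu(Q)$. By (4.1), $R_U\succeq r_{UU}-\tau^2I$ and $R_W\preceq r_{WW}+\tau^2I$. Expanding the squares below, the cross terms cancel:
$$\|D\varphi\|^2-\textstyle\sum_a\|Q_a^\dagger\varphi-\varphi P_a^\dagger\|^2=\operatorname{Tr}(\varphi^\dagger\mu(Q)\varphi)-\operatorname{Tr}(\varphi\,\mu(P)\varphi^\dagger).$$
Since $\varphi$ is graded, $\Theta_W\varphi=\varphi\Theta_U$. The right side therefore equals
$$\operatorname{Tr}(\varphi R_U\varphi^\dagger)-\operatorname{Tr}(\varphi^\dagger R_W\varphi)\ge(3\gamma-2\tau-2\tau^2)\|\varphi\|^2\ge\gamma\|\varphi\|^2.\qquad\square$$

We will use a consequence of (4.1). Every $\tau$-split $B$ satisfies
$$\|F^\dagger P-QF^\dagger\|\le4n^2\tau,\qquad\|D^*E\|\le5n^2\tau.\tag{C.1}$$

*Proof of Lemma 5.3.* Put $\tau=K^{-4}$. Choose $s\ge1$ such that
$$x:=(s^2-1)\|E\|^2\in[\gamma/2,\gamma].$$
Then $s\le1+1/\|E\|$.

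To find $s$, let $\eta$ be the largest modulus of a real or imaginary part of an entry of $E$, and write $s=1+y/\eta$. As $y$ runs over $[0,1]$, the value $x$ increases from $0$ to at least $1$, with derivative at most $\mathsf{poly}(n,m)$. So bisection takes $O(\log(mK))$ rounds.

The step replaces $E$ by $sE$ and $F$ by $F/s$. By (4.1), up to terms of total norm at most $2\tau^2$, the new diagonal blocks of the residual are
$$r_{UU}-(s^2-1)E^\dagger E\qquad\text{and}\qquad r_{WW}+(s^2-1)EE^\dagger .$$
The gap gives $\operatorname{Tr}(r_{UU}E^\dagger E)-\operatorname{Tr}(r_{WW}EE^\dagger)\ge2\gamma\|E\|^2$. So the squared norms of these two blocks sum to at most
$$\|r\|^2-4\gamma x+2x^2\le\|r\|^2-\gamma^2 .$$

By transversality and (C.1), the new off-diagonal block has norm at most
$$s\|D^*E\|+4n^2\tau\le5n^2\tau+\gamma/10+4n^2\tau\le\gamma/5 .$$
Hence the new squared residual is at most
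$$\Delta^2+6n\tau-\gamma^2+\frac{2\gamma^2}{25}\le\Delta^2-\frac{\gamma^2}2=\Big(1-\frac1{32n^4}\Big)\Delta^2.\qquad\square$$

*Proof of Lemma 5.4.* Consider one Newton step from a $K^{-4}$-split $B$ with $\|E\|\le K^{-6}$. The tuple $D\varphi$ is the orthogonal projection of $E$ onto the range of $D$. With Lemma 5.1, this gives
$$D^*(E-D\varphi)=0,\qquad\|D\varphi\|\le\|E\|,\qquad\|\varphi\|\le K\|E\| .$$
The new blocks are
$$P'=P-F\varphi,\qquad Q'=Q+\varphi F,\qquad F'=F,\qquad E'=E-D\varphi-\varphi F\varphi .$$
Hence $\|B'-B\|\le2\|E\|$.

Let $D'$ be the map $D$ for $B'$. Then $D'^*E'=-D^*(\varphi F\varphi)+(D'-D)^*E'$, and so
$$\|D'^*E'\|\le4n^2\|F\|\|\varphi\|^2+2\|F\|\|\varphi\|\|E'\|\le4n^2K^{-2}\|E\|^2+\frac{\gamma}{20}\|E'\| .$$
If $B'$ is not transversal, then the left side is at least $\gamma\|E'\|/10$. It follows that
$$\|E'\|\le\frac{80n^2}{\gamma K^2}\|E\|^2\le\|E\|^2.\tag{C.2}$$

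Now suppose that the initial $K^{-7}$-split representation is not transversal. By (C.1), it has $\|E\|\le(50n^2/\gamma)K^{-7}=K^{-6}/2$.

We argue by induction on the steps. By (C.2), $\|E\|$ squares from one non-transversal iterate to the next. So all iterates stay within distance $2K^{-6}$ of the first, and are $(K^{-7}+2K^{-5})$-split. This keeps the hypotheses of the one-step analysis valid, and proves (a) and (b). The norms of the maps $\varphi$ sum to at most $K^{-5}$, which gives (c). $\square$

## D Missing Proofs for Section 6

*Proof of Corollary 6.2.* Apply Theorem M1 with accuracy a power of two just below $\varepsilon/(8n^{5/2}N)$. A violating subrepresentation shows that $A$ is not scalable. Otherwise, Lemma 3.2 shows that $A$ is scalable and that $f(g^\dagger g)$ is within $\varepsilon/2$ of $\inf f$.

To evaluate $f(g^\dagger g)$, we need logarithms of the numbers $|\det g_v|^2$. Each of them is produced by $T$ operations from rational inputs, where $T$ is polynomial. So its binary exponent has $O(T+\log\log(MN))$ bits. Binary search with repeated squaring finds the exponent, and a power series handles the mantissa.

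For a Brascamp–Lieb datum, clear the denominators of the maps. This changes $\mathrm{BL}$ by an explicit factor. We may assume $\sum p_jd_j=d$ and $p_j\le1$, since otherwise $\mathrm{BL}=\infty$.

Take a source $\mathbb R^d$ of weight $1$, sinks $\mathbb R^{d_j}$ of weights $-p_j$, and arrows $L_j$. The absence of violating subrepresentations is exactly the finiteness criterion of [BCCT08]. Lieb's theorem [Lie90] states that
$$\mathrm{BL}^{-2}=\inf_{Y_j\succ0}\frac{\det\big(\sum_jp_jL_j^{\mathsf T}Y_jL_j\big)}{\prod_j(\det Y_j)^{p_j}} .$$
Minimizing $f$ first over the source block therefore gives
$$\inf f=d-\textstyle\sum_jp_jd_j\ln p_j-2\ln\mathrm{BL}.\qquad\square$$

Minimizing $f$ first over the sink blocks instead gives a second formula, which we use in Appendix F:
$$\mathrm{BL}^{-2}=\inf_{Z\succ0}\frac{\prod_j\det(L_jZL_j^{\mathsf T})^{p_j}}{\det Z}.\tag{D.1}$$

*Proof of Corollary 6.3.* We attach flags to the two sides of the operator, a standard device (see [CG02, Fra18]). Take vertices $V_{\rm in}=V_{\rm out}=\mathbb C^d$, of weights $p_d$ and $-q_d$, joined by the arrows $A_a$. Given $d\times d$ matrices $Y$ and $Z$, add the following for each $1\le j<d$:

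- a vertex $\mathbb C^j$ of weight $p_j-p_{j+1}$, with an arrow $\iota_j$ into $V_{\rm in}$ given by the first $j$ columns of $Y$;
- a vertex $\mathbb C^j$ of weight $-(q_j-q_{j+1})$, with an arrow from $V_{\rm out}$ given by the first $j$ rows of $Z$.

Suppose $Y,Z$ are invertible, and consider a $\zeta$-scaling of this representation. The scaled $\iota_j$ satisfies $\|\iota_j^\dagger\iota_j-(p_j-p_{j+1})I\|\le\zeta$. So $\iota_j\iota_j^\dagger$ is within $\zeta$ of $(p_j-p_{j+1})\Pi_j$, where $\Pi_j$ projects onto the image of $\iota_j$.

These images are nested. The equation at $V_{\rm in}$ therefore puts $\sum_aB_a^\dagger B_a$ within $d\zeta$ of $p_dI+\sum_j(p_j-p_{j+1})\Pi_j$, whose spectrum is $p$. The other side is symmetric. With $\zeta=\varepsilon/(2d)$, a final approximate diagonalization solves (1.1).

Conversely, suppose (1.1) can be solved to every accuracy. Given a solution $L,R$ of accuracy $\zeta$, take $Y=R$ and $Z=L$. Scaling the new vertices by suitable scalars gives residual at most $3\zeta$. For small $\zeta$, Lemma 3.1(a) then rules out violating subrepresentations.

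Call $(Y,Z)$ *bad* if $Y$ or $Z$ is singular, or if a violating subrepresentation exists. The bad set is Zariski closed, because Grassmannians are projective. We have just shown that it is a proper subset. So its real points have empty interior.

The bad set has an existential description whose polynomials do not involve $p$ or $q$. Lemma 3.4(b) thus gives a good integer pair with entries at most $M^{2^{\mathsf{poly}(d,m)}}$. Apply Theorem M1 to this pair. If the pair is singular, or a violating subrepresentation is reported, then (1.1) cannot be solved to every accuracy. $\square$

## E Missing Proofs for Section 7

*Proof of Lemma 7.1.* For a tuple $Z$ of $d\times d$ matrices, write $Z\otimes A=\sum_aZ_a\otimes A_a$. By Derksen and Makam [DM17], $A$ has no violating subrepresentation if and only if $\det(Z\otimes A)\ne0$ for some such $Z$.

**A hitting set.** We follow [HS80]. Let $\ell=md^2+1$. Consider the tuples $(A,Z^1,\dots,Z^\ell)$ with $A$ scalable and $\det(Z^j\otimes A)=0$ for all $j$. They form a set of dimension at most
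$$md^2+\ell(md^2-1)<\ell md^2 .$$
So its projection to $(Z^1,\dots,Z^\ell)$ lies in a proper subvariety. Lemma 3.4(b) gives explicit integer tuples $Z^1,\dots,Z^\ell$ outside this projection. Thus $A$ is scalable if and only if some $\det(Z^j\otimes A)$ is nonzero.

Assume that $A$ is scalable. Let $Z$ be a tuple $Z^j$ that maximizes $|\det(Z^j\otimes A)|$. The same index is maximizing for every $g\cdot A$, since all the determinants change by a common factor.

The set $\mathcal K=\{B:\|r(B)\|\le1/(2d)\}$ is compact and consists of scalable tuples, by Lemma 3.1. So $\sum_j|\det(Z^j\otimes B)|^2$ has a positive minimum on $\mathcal K$, and Lemma 3.4(a) bounds this minimum from below.

The orbit of $A$ contains some $B\in\mathcal K$. By Cramer's rule, there is an explicit $\Lambda=2^{2^{\mathsf{poly}(d,m)}}$, independent of $A$, such that
$$\|Z\|,\quad\|B\|,\quad\|(Z\otimes B)^{-1}\|\ \le\ \Lambda .$$

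**Finding a comparable scaling.** Regard the $d^2$ blocks of $(Z\otimes A)^{-1}$ as maps $V_2\to V_1$. Together with the $A_a$, they form a tuple $C=(C_b)$ of $n\times n$ matrices, where $n=2d$. Replacing $A$ by $g\cdot A$ replaces $C$ by $g\cdot C$. So some $g\cdot C$ has norm at most $2\Lambda$.

It follows that the positive map $\mathcal S(X)=(2\Lambda)^{-2}\sum_bC_bXC_b^\dagger$ has spectral radius at most $1$. Its characteristic polynomial has real coefficients of modulus at most $2^{n^2}$.

Put $X_k=\sum_{i<k}\mathcal S^i(I)$ and $X=X_{n^2}$. By Cayley–Hamilton, $\mathcal S^{n^2}(I)\preceq2^{n^2}X$. Hence
$$\mathcal S(X)\preceq(1+2^{n^2})X.\tag{E.1}$$

We now factor $X$ approximately, without square roots. Let $P_1=I$. Given a graded $P_k$, form the wide matrix
$$Y=[\,I,\ C_1P_k/(2\Lambda),\ C_2P_k/(2\Lambda),\ \dots],\qquad\text{so that}\quad YY^\dagger=I+\mathcal S(P_kP_k^\dagger).$$
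Each column of $Y$ lies in $V_1$ or in $V_2$. Run Gaussian elimination on $Y$, taking as pivot the largest entry of each successive row. The selected columns of $Y$ form a graded matrix $P_{k+1}$, and $P_{k+1}^{-1}Y$ has entries of modulus at most $2^n$.

Thus $P_{k+1}P_{k+1}^\dagger\preceq YY^\dagger\preceq c\,P_{k+1}P_{k+1}^\dagger$, with $c=4^n\mathsf{poly}(n,m)$. By induction, $P=P_{n^2}$ satisfies $PP^\dagger\preceq X\preceq c^{n^2}PP^\dagger$. With (E.1), this gives
$$\|P^{-1}\cdot C\|^2\le n(2\Lambda)^2(1+2^{n^2})c^{n^2}.$$

Let $\Lambda'$ be an integer upper bound for the right side, and put $A'=P^{-1}\cdot A$. Then $\|A'\|\le\Lambda'$ and $\|(Z\otimes A')^{-1}\|\le\Lambda'$. So $Z\otimes\widetilde A$ is invertible whenever $\|\widetilde A-A'\|\le1/(2\Lambda\Lambda')$. Take $g=P^{-1}$ and $\Gamma=2\Lambda\Lambda'$. $\square$

## F Missing Proofs for Section 8

Fix an ordered basis $e_1,\dots,e_d$ of determinant $\pm1$. The *pivots* of $L_j$ are the vectors $e_k$ whose images are not in the span of the images of the earlier basis vectors. Let $S_j$ be their index set, and let $\pi_j=\det(L_je_k)_{k\in S_j}$.

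The following lemma is an instance of factorization along critical subspaces [BCCT08].

**Lemma F.1.** *If $\sum_{j:\,k\in S_j}p_j=1$ for every $k$, then $\mathrm{BL}=\prod_j|\pi_j|^{-p_j}$.*

*Proof.* Write $Z\succ0$ as $\sum_kz_kv_kv_k^{\mathsf T}$, with $z_k>0$ and $v_k\in e_k+\operatorname{span}(e_1,\dots,e_{k-1})$. Then $\det Z=\prod_kz_k$ and $\det(L_jv_k)_{k\in S_j}=\pi_j$. By Cauchy–Binet,
$$\det(L_jZL_j^{\mathsf T})\ge\pi_j^2\textstyle\prod_{k\in S_j}z_k .$$
So the ratio in (D.1) is at least $\prod_j|\pi_j|^{2p_j}$.

For the reverse inequality, take $v_k=e_k$ and $z_k=u^{-k}$, and let $u\to\infty$. Among index sets whose images form a basis, $S_j$ is the unique one of least sum. Its term therefore dominates the Cauchy–Binet expansion. $\square$

*Proof of Proposition 8.1.* Let $\ell_0$ be the unit vector of the coordinate $a_0$. For $k\ge1$, let $\ell_k$ be supported on the coordinates $(a_k,b_k,c_k)$, with values

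- $(1,x_i,x_j)$ if gate $k$ is a sum or difference;
- $(1,x_i,x_ix_j)$ if gate $k$ is a product.

Then $a_k(\ell_k)=1$ and $o_k(\ell_k)=x_k$. Let $\hat b_k,\hat c_k$ be the unit vectors of the coordinates $b_k,c_k$. We use the ordered basis
$$\ell_0,\dots,\ell_s,\quad\hat c_s,\hat b_s,\quad\hat c_{s-1},\hat b_{s-1},\quad\dots,\quad\hat c_1,\hat b_1,$$
which has determinant $\pm1$.

The map $(a_i+a_k,\,o_i+b_k)$ sends both $\ell_i$ and $\ell_k$ to $(1,x_i)$. It sends $\hat b_k$ to $(0,1)$, and it kills all other basis vectors that precede $\hat b_k$.

The map $(a_j+t_k,\,o_j+c_k)$ sends $\ell_j$ to $(1,x_j)$, and $\ell_k$ to a multiple of $(1,x_j)$. It sends $\hat c_k$ to $(0,1)$, and it kills all other basis vectors that precede $\hat c_k$.

This verifies the two rank-two rows of the table, and the other rows are immediate. All pivot determinants are $\pm1$, except that the one for $o_s$ is $x_s$.

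Suppose $x_s\ne0$. Each $\hat b_k$ and each $\hat c_k$ receives total exponent $(1-3^{-k})+3^{-k}=1$. Each $\ell_k$ with $k<s$ receives total exponent $1$ by the choice of $w_k$, and $\ell_s$ receives $(1-3^{-s})+3^{-s}=1$. Lemma F.1 gives the claimed formula.

Suppose $x_s=0$. Then $o_s$ vanishes on $U=\operatorname{span}(\ell_0,\dots,\ell_s)$. So $\sum_jp_j\dim L_jU=\dim U-3^{-s}$, and $\mathrm{BL}=\infty$. $\square$

*Proof of Theorem M3.* **Upper bounds.** Simulate Corollary 6.2, storing each rational number as a quotient of two straight-line programs. Each comparison is then decided by a PosSLP oracle [ABKM09]. This proves the upper bounds in (a) and (b).

**Hardness in (b).** By Proposition 8.1, testing whether a straight-line program outputs zero reduces to testing whether $\mathrm{BL}=\infty$. The former problem is equivalent to PIT [ABKM09].

**Hardness in (a).** By Proposition 8.1, one query with $\varepsilon=3^{-s}/100$ approximates $\log_2|x|$ to within $0.1$, for any nonzero $x$ given by a program of length $s$.

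To decide whether $z>0$, put $w=6z-3$. This number is odd, has $|w|\ge3$, and is positive exactly when $z$ is. One query gives an integer $k\ge1$, of polynomial bit length, with $\big|\log_2|w|-k\big|\le0.6$.

The number $w+2^k$ is odd, hence nonzero, and has a short program by repeated squaring. If $w>0$, then $|w+2^k|\ge1.6\cdot2^k$. If $w<0$, then $|w+2^k|\le0.6\cdot2^k$. A second query distinguishes the two cases.

**Part (c).** Take $x_1=x_0+x_0$ and $x_k=x_{k-1}^2$ for $k\ge2$, so that $x_s=2^{2^{s-1}}$. Replace the last map $o_s$ by $a_s$. Lemma F.1 now gives $\mathrm{BL}=1$.

Replacing $a_s$ in this last map by $a_s-c_s/x_s$ is a perturbation of norm $1/x_s$. The perturbed form vanishes on $\operatorname{span}(\ell_0,\dots,\ell_s)$. So the perturbed datum has a subrepresentation of weight $3^{-s}$, and by Lemma 3.1(a) all its scalings have residual at least $3^{-s}/\sqrt n=2\varepsilon$.

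Let $g$ be an $\varepsilon$-scaling of the unperturbed datum. If $\kappa(g)\le x_s$, then Lemma 3.1(c) gives
$$2\varepsilon\le\varepsilon+10n^2\kappa(g)/x_s .$$
In either case $\kappa(g)\ge\varepsilon x_s/(10n^2)=2^{2^{\Omega(s)}}$. A rational matrix of this condition number needs $2^{\Omega(s)}$ bits. $\square$
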